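\documentclass[12pt]{amsart}
\usepackage[textwidth=400pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\A{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\cc{\mathfrak c}
\newcommand\TT{\mathbf T}
\newcommand\Cb{\overline C}
\newcommand\Vb{\overline V}
\newcommand\Pic{\operatorname{Pic}}

\begin{document}

\title[Severi varieties on surfaces]{Severi varieties on surfaces:\\ degeneration to lower genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any smooth projective surface, any integral curve of degree $n$ can be deformed to a curve of geometric genus $O(n^{2-\theta})$, through integral curves and without ever raising the genus. Here $\theta>0$ is an absolute constant.

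This gives the degeneration step of the Severi problem on every surface, outside a range of small genera. It applies to all components of the Severi varieties, including those which are nonreduced or have excess dimension.

The main tool is a description of the obstructions that appear when a curve breaks into a reducible or nonreduced divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation}
Let $L$ be a line bundle on a smooth complex projective surface $S$, and let
$$
V_g(L)\ \subset\ |L|
$$
be the locus of integral curves of geometric genus $g$. Write $g+\delta$ for the arithmetic genus. Kool and Thomas \cite{KT} identify the degree of this Severi variety with a reduced Gromov-Witten invariant, and with a combination of reduced stable pair invariants. Their main hypothesis is that $L$ is $(2\delta+1)$-very ample, which keeps reducible and nonreduced curves out of the way \cite[Proposition 5.1]{KT}. It bounds $\delta$ linearly in the degree of $L$, whereas the arithmetic genus is quadratic in the degree.

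For most values of $\delta$, then, the bad curves cannot be ignored, and little is known about $V_g(L)$. It can be obstructed \cite{CS} and it can have components of excess dimension \cite{CC}. Even the first question about its boundary has had no general answer:
\begin{equation}\label{question}
\parbox{0.82\textwidth}{\emph{Does every component of $V_g(L)$ contain in its closure an integral curve of smaller genus?}}
\end{equation}
For the plane, degenerating to smaller genus is the main step in Harris's solution of the Severi problem \cite{Ha}. Degeneration theorems of this kind are also known for certain toric surfaces \cite{CHT}, and for the primitive class on a general K3 surface \cite{Ch, BL}. On an arbitrary surface, the irreducibility theorem of \cite{Ba} applies when $L$ is $(2\delta-1)$-spanned.

It is easy to make a curve in a large family more singular, by imposing linear conditions. The difficulty is that the curve may then break. Each component $\Gamma$ of the limit brings its own obstruction space $H^0(K_S|_\Gamma)^*$, while the semi-regularity map removes only one copy of $H^2(\O_S)$. If some components are multiple, we do not even have a finite dimensional local model. So it is not clear that the limit can be made integral again while the new singularity is kept.

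\subsection*{Our results}\ \smallskip

\noindent\textbf{Surfaces.}
Fix an ample line bundle $A$ on $S$ and measure degrees with it. We answer \eqref{question} with no assumption on $S$, on the positivity of $L$, or on the component.

\begin{theorem}\label{main}
There are constants $\theta>0$ and $c_0$, the first absolute and the second depending only on $(S,A)$, with the following property. Let $n=L.A$ and suppose that
\begin{equation}\label{range}
g\ \ge\ c_0\,n^{2-\theta}.
\end{equation}
Then the closure of every irreducible component of $V_g(L)$ contains an integral curve of geometric genus less than $g$.
\end{theorem}

For high multiples of an ample line bundle, \eqref{range} holds for all but a vanishing proportion of the possible genera. The new curve lies in some component of its own Severi variety, so the theorem can be applied repeatedly.

\begin{corollary}
Every integral curve of degree $n$ in $S$ can be joined to an integral curve of geometric genus less than $c_0\,n^{2-\theta}$ by a path of integral curves in its linear system, along which the geometric genus never increases. \hfill$\square$
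\end{corollary}

\noindent\textbf{K3 and rational surfaces.}
When the deformation theory of integral curves is good, we can add one node at a time.

\begin{theorem}\label{K3}
Suppose that $S$ is a K3 surface, or that $S$ is rational and $K_S.L\le-\sqrt n$. Assume \eqref{range}. Then the general member of every component of $V_g(L)$ is nodal, and the closure of the component contains a component of $V_{g-1}(L)$.
\end{theorem}

In the range \eqref{range}, this extends Chen's theorem \cite{Ch} to all classes on all projective K3 surfaces. For nodality on K3 surfaces see also \cite{DS}.
\medskip

\noindent\textbf{Method.}
As in \cite{Ha, CH} we fix the intersection of our curves with a hyperplane section. This gives an affine family of integral curves, with all the bad curves at infinity. We go to infinity deliberately, and find there a divisor
$$
X_0=\Theta+C_0.
$$
Here $C_0$ is an integral curve of large genus with new singularities at many general points. About $\Theta$ we know nothing.

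We then minimise, on the affine family, a function measuring the distance to these singularities. If none of them can be kept, the Lagrange multipliers give a relation between them. By Serre duality the relation is a function on the nearby curves, holomorphic up to a small error. Halphen's counting argument shows that this function satisfies an approximate polynomial equation over $S$ of bounded degree. From the equation we extract an honest function of small degree on the normalisation of $C_0$. Too many such functions contradict Castelnuovo's bound. The divisor $\Theta$ enters the argument only through its degree.

We do not prove that Severi varieties are irreducible, or that reduced invariants are enumerative beyond the range of \cite{KT}. Our $\theta$ is small, and we do not know whether one can take $\theta=1$.
\medskip

\noindent\textbf{Organisation.}
Section \ref{large} collects estimates for curves of large genus and constructs the affine family. Section \ref{force} produces $X_0$. Section \ref{obs} describes the obstructions at $X_0$, and Section \ref{regen} proves the two theorems.

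\subsection*{Notation}\ \smallskip

\begin{tabular}{ll}
$K$ & the canonical bundle of $S$\\
$V,\ \Vb$ & a component of $V_g(L)$ and its closure in $|L|$\\
$\Cb$ & the normalisation of an integral curve $C$\\
genus of $C$ & the genus of $\Cb$\\
$\cc_s\subset\O_S$ & the adjoint (conductor) ideal of the curve $\{s=0\}$\\
$\delta(C,p)$ & the $\delta$-invariant of $C$ at $p$\\
$c$ & a constant depending only on $(S,A)$\\
$O(1)$ & a quantity at most $c\,(2+n^2/g)^B$, with $B$ absolute\\
$O(n)$ & $O(1)\cdot n$
\end{tabular}
\medskip

We will prove both theorems under the assumption that $n$ exceeds finitely many quantities of size $O(1)$. Since $g\le cn^2$, this follows from \eqref{range} when $\theta$ is small and $c_0$ is large.

Replacing $A$ by a multiple, we assume that $A$ and $A\pm K$ are very ample, and that smooth curves in $|A|$ have genus greater than $h^1(\O_S)$. The second hypothesis of Theorem \ref{K3} becomes $K.L\le-\sqrt n/c$.

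\section{Curves of large genus}\label{large}

\subsection{Castelnuovo and Halphen}
Curves of degree $e$ in $S$ have arithmetic genus at most $ce^2$, and move in families of dimension at most $ce^2$. So for a finite set of very general points of $S$,
\begin{equation}\label{gen1}
\text{a curve of degree $e$ contains at most $ce^2$ of the points.}
\end{equation}
Any $k$ of the points are cut out by curves in $|jA|$ with $j\le c\sqrt k$. Intersecting with such a curve, we find that
\begin{equation}\label{gen2}
\parbox{0.8\textwidth}{a curve of degree $n$ has multiplicity $\ge M$ at no more than $cn^2/M^2$ of the points.}
\end{equation}

Call an integral curve \emph{large} if its degree is at most $n$ and its genus is at least $n^2/O(1)$. Its degree is then at least $n/O(1)$, so it lies in no curve of degree $O(1)$.

\begin{lemma}\label{cast}
Let $C$ be large and $l\ge1$. A line bundle on $\Cb$ of degree at most $ln$ has at most $O(1)\,l^2$ independent sections.
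\end{lemma}

\begin{proof}
If it has a section then its tensor product with $A$ maps $\Cb$ birationally into some $\PP^r$, with degree at most $2ln$. By Castelnuovo's bound \cite[Chapter III]{ACGH} the genus is at most $(2ln)^2/2(r-1)$.
\end{proof}

The next lemma is Halphen's classical argument that a space curve of large genus lies on a surface of small degree.

\begin{lemma}\label{halphen}
Let $C$ be large, and let $\psi\ne0$ be a rational function of degree $O(n)$ on $\Cb$. There is a curve of degree $O(1)$ in $S$ such that, for every $p\in C$ off this curve, the following hold.
\begin{enumerate}
\item[(i)] The function $\psi$ has no zero or pole over $p$.
\item[(ii)] If $\psi$ takes the same value on each of a set of branches of $C$ at $p$, then on these branches it is the restriction of a single holomorphic function on a neighbourhood of $p$ in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
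The polynomials $P(y)=\sum_{l\le j}f_ly^l$ with $f_l\in H^0(jA)$ form a space of dimension at least $j^3/c$. The $P(\psi)$ are sections of a line bundle of degree $j\cdot O(n)$. So by Lemma \ref{cast} there is a nonzero $P$ with $P(\psi)=0$ for some $j=O(1)$. Choose it of minimal degree in $y$. Its constant and leading coefficients are nonzero, and (i) holds off their zero loci.

By minimality $P'(\psi)\ne0$. Applying (i) to $P'(\psi)/f_0$, we may enlarge the curve so that $P'(\psi)$ does not vanish over $p$. Then (ii) is the implicit function theorem for $P=0$.
\end{proof}

\subsection{Families}
We use the following standard facts \cite{DH, DS}. Let $C=\{s=0\}$ be a general member of an irreducible family of integral curves. Tangent vectors to the family inject into $H^0(\Cb,\omega_{\Cb}\otimes K^{-1})$, and vanish where $\Cb\to S$ ramifies. For a family in $|L|$ they are represented by sections of $L\otimes\cc_s$. In particular,
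\begin{equation}\label{upper}
\parbox{0.8\textwidth}{a family of integral curves of degree $e$ and genus $\gamma$ has dimension at most $\gamma+e$.}
\end{equation}
Also $V$ has codimension at most $\delta$ in $|L|$. So Riemann-Roch gives
\begin{equation}\label{lower}
\dim V\ \ge\ \dim|L|-\delta\ \ge\ g-K.L-c.
\end{equation}
On the other hand, if $C\in|L|$ is large of genus $\gamma$, and $D$ is an effective divisor on $\Cb$ of degree at most $2n$, then by Lemma \ref{cast}
\begin{equation}\label{RR}
h^0\big(\omega_{\Cb}\otimes K^{-1}(-D)\big)\ \le\ \gamma-K.L-\deg D+O(1).
\end{equation}

\begin{lemma}\label{almostnodal}
Let $W\subset|L|$ be irreducible, with general member $C$ large of genus $\gamma$. If $\dim W\ge\gamma-K.L-O(1)$, then the singular points of $C$ other than nodes have total $\delta$-invariant $O(1)$.
\end{lemma}

\begin{proof}
Applying \eqref{RR} to any set of at most $n$ cusps shows that there are $O(1)$ ordinary cusps.

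Now take the singular points which are neither nodes nor ordinary cusps. List them as $q_1,q_2,\ldots$, each followed by the singular points infinitely near to it, and let $m_i\ge2$ be the multiplicities. Put $a_i=2$ if $q_i$ is a point of $S$ and $a_i=1$ if it is infinitely near. Fixing $q_1,\ldots,q_k$ lowers the dimension of $W$ by at most $\sum_{i\le k}a_i$. Passing to the blow up of these points, we see that the tangent vectors to the smaller family vanish on a divisor of degree $\sum_{i\le k}m_i$. So \eqref{RR} gives
$$
\sum_{i\le k}(m_i-a_i)=O(1)\qquad\text{whenever}\qquad\sum_{i\le k}m_i\le2n.
$$
Each double point of $C$ in the list is followed by an infinitely near point. Therefore $\sum_{i\le k}m_i\le4\sum_{i\le k}(m_i-a_i)+2$. Since $m_i\le n$, induction on $k$ shows that the sum of all the $m_i$ is $O(1)$.
\end{proof}

\subsection{An affine family of integral curves}

\begin{lemma}\label{integral}
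Let $C\in V$ and $E\in|A|$ be general. Then any $X\in|L|$ which cuts out the divisor $C\cap E$ on $E$ is integral.
\end{lemma}

\begin{proof}
If not, a component of $X$ cuts out a proper nonempty subset of the $n$ points $C\cap E$. As $E$ varies, the monodromy permutes these points by the full symmetric group \cite[Chapter III]{ACGH}. So every subset of the same size is cut out by a curve in $S$. Hence $\O_E(p-q)$ comes from $\Pic(S)$ for all $p,q\in C\cap E$.

The genus of $E$ exceeds $h^1(\O_S)$, so the map $E\to\Pic(E)/\Pic^0(S)$ is nonconstant. The pairs $(p,q)$ are therefore confined to countably many curves in $E\times E$. But $\dim V\ge2$, so a general member of $V$ can be made to pass through two general points of $E$.
\end{proof}

Since $V$ may be obstructed, we have no direct description of its tangent spaces. We will describe a subfamily as a limit of unobstructed ones. Fix a nonzero $u\in H^0(A-K)$. Given $f\in H^0((a-1)A)$ and $s\in H^0(L)$ defining an integral curve, put
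\begin{equation}\label{TT}
\TT_s\ :=\ uf\cdot H^0\big(\O(K+L-aA)\otimes\cc_s\big)\ \subset\ H^0(L).
\end{equation}
Since $H^1(K-aA)=0$, adjunction maps $\TT_s$ onto $H^0(\omega_{\Cb}\otimes A^{-a})$.

\begin{proposition}\label{cone}
There are a number $a=O(1)$, a nonzero section $f$ as above, a closed irreducible cone $U\subset H^0(L)$ with normalisation $U^\nu$, a closed irreducible subcone $Z\subset U^\nu$, and a nonzero linear function $\beta$ on $Z$, with the following properties.
\begin{enumerate}
\item[(i)] The general point of $U$ defines an integral curve.
\item[(ii)] The general point of $Z$ defines a curve in $V$, and $\dim Z\ge g-O(n)$.
\item[(iii)] Every point of $Z$ with $\beta\ne0$ defines an integral curve.
\item[(iv)] A general point $z\in Z$ is a limit of general points $s\in U^\nu$ along which
$$
\lim\TT_s\ \subset\ T_zZ\cap\ker\beta,\qquad T_zZ\ \subset\ \lim T_sU.
$$
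\end{enumerate}
\end{proposition}

Tangent spaces at general points are regarded as subspaces of $H^0(L)$. In the proof, and again in Section \ref{regen}, we use Thom's condition for a map to a curve \cite{Hi}:
\begin{equation}\label{thom}
\parbox{0.82\textwidth}{if an irreducible variety dominates a smooth curve, then at a general point of a component of any fibre, the tangent spaces of general fibres converge to the tangent space of that component.}
\end{equation}

\begin{proof}
Let $C=\{s_1=0\}$ and $E$ be as in Lemma \ref{integral}. By \eqref{lower} and \eqref{RR}, the map $H^0(L)\to L\otimes\O_S/\cc_{s_1}$ has corank $O(1)$. Together with Lemma \ref{almostnodal}, this shows that we can divide the singular points of $C$ into two sets. The first consists of nodes imposing independent conditions on $H^0(L)$. The second, $\Sigma$, has total $\delta$-invariant $O(1)$.

The sections near $s_1$ for which the nodes of the first set persist form a smooth germ. Let $U$ be its Zariski closure. Then (i) holds, and $T_sU\supset H^0(L\otimes\cc_s)$ for general $s$. The germ determines a lift of $s_1$ to $U^\nu$.

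Choose $f$ of degree $O(1)$ vanishing on $E$, and vanishing to order $2\delta(C,x)+2$ at each $x\in\Sigma$. Consider
$$
\pi\colon U^\nu\longrightarrow H^0(L)\big/f\cdot H^0(L-(a-1)A).
$$
At a general point $s$ the tangent space to the fibre of $\pi$ contains $\TT_s$, which has dimension at least $g-O(n)$. Take the limit of these fibres along a curve joining a general point to $s_1$. Let $Z_1$ be a component of the limit through $s_1$, and let $Z$ be the closure of $\C^*\cdot Z_1$. On $Z$ we have $\pi=\beta\cdot\pi(s_1)$, which defines $\beta$.

Now (iii) is Lemma \ref{integral}, and (iv) follows from \eqref{thom}. Curves of $Z_1$ near $C$ keep the nodes of the first set. They keep the singularities at $\Sigma$ too, because a plane curve singularity is determined by its $(2\delta+1)$-jet \cite{GLS}. So they have genus $g$, and they lie in $V$ because $C$ is general. This proves (ii).
\end{proof}

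\section{Forcing singularities}\label{force}

Let $Z^\nu$ be the normalisation of $Z$. For a point $z\in Z^\nu$ other than the vertex, write $X_z\in\Vb$ for its curve. Suppose that $X_z$ is reduced at $p$, and choose a Milnor ball about $p$. The general points of $Z^\nu$ near $z$ form a connected set, so their curves all have the same total $\delta$-invariant $\delta'$ in the ball. Define the \emph{gain} of $z$ at $p$ to be
$$
\delta(X_z,p)-\delta'\ \ge\ 0.
$$
By the semicontinuity of $\delta$, the gain at $p$ cannot decrease when $z$ specialises, as long as the curve stays reduced at $p$. If $X_z$ is integral and has positive gain somewhere, its genus is less than $g$.

\begin{proposition}\label{X0}
There are a point $z_0\in Z^\nu$ and a set $J$ of at least $n^2/O(1)$ very general points of $S$ such that
\begin{enumerate}
\item[(i)] $X_{z_0}=\Theta+C_0$, where $C_0$ is large and $\Theta$ is disjoint from $J$, and
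\item[(ii)] at each $p\in J$ the gain of $z_0$ is positive and $\delta(C_0,p)=O(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By a \emph{stage} we mean a closed irreducible subvariety $Y\subset\PP(Z^\nu)$ whose general curve is $\Theta+C$, with $\Theta$ fixed and $C$ integral. Let $e$ and $\gamma$ be the degree and genus of $C$, and set $d=\gamma-\dim Y$. By \eqref{upper} we always have $d\ge-n$. We start from $Y=\PP(Z^\nu)$, for which $\Theta=0$ and $d\le O(n)$.
\smallskip

\noindent\emph{One step.}
Fix an integer $M=O(1)$, to be chosen below. Pick a new very general point $p$. Let $Y'$ be a component of the locus of curves in $Y$ with multiplicity at least $M$ at $p$. We call its codimension in $Y$ the \emph{cost} of the step; it is at most $M^2$.

Write the general curve of $Y'$ as $\Theta+\sum m_iC_i$, where $C_i$ is integral of degree $e_i$ and genus $\gamma_i$. Put $\ell=\gamma-\sum\gamma_i$. Stable reduction and Riemann-Hurwitz show that $\ell\ge0$, and that
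\begin{equation}\label{double}
\ell\ge\gamma_i-1\quad\text{if }m_i\ge2.
\end{equation}
Keep a component with the largest ratio $\gamma_i/e_i$. Fix all the others and add them to $\Theta$. By \eqref{upper}, fixing $C_j$ lowers the dimension by at most $\gamma_j+e_j$. The new invariants therefore satisfy
\begin{equation}\label{step}
d_{\rm new}\le d+\text{cost}-\ell+(e-e_{\rm new}),\qquad
\frac{\gamma_{\rm new}}{e_{\rm new}}\ge\frac{\gamma-\ell}{e}\,.
\end{equation}

Let $c$ be such that $\gamma\le ce^2$ for all curves, and put $\eta=(g/n^2)^2/16c$. Suppose that the total cost of the steps so far is at most $\eta n^2$. By the first inequality in \eqref{step}, the sum of all the $\ell$ is at most $2\eta n^2$. As long as $\gamma/e\ge g/2n$ we have $e\ge g/2cn$. So by the second inequality, $\gamma/e$ falls from its initial value $g/n$ by at most $4c\eta n^3/g=g/4n$ in total. By induction, then,
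$$
\gamma/e\ \ge\ g/2n\qquad\text{and}\qquad\gamma\ \ge\ g^2/4cn^2\ =\ 4\eta n^2
$$
throughout. Thus the component that we keep is large, and by \eqref{double} it has multiplicity one. We reach a new stage, of dimension at least $2\eta n^2$, and can take another step.
\smallskip

\noindent\emph{The total cost.}
There are three kinds of step.
\begin{enumerate}
\item[(a)] The curve $\sum m_iC_i$ is not integral.
\item[(b)] It is integral, and the general point of $Y'$ has gain zero at $p$.
\item[(c)] It is integral, and the gain is positive.
\end{enumerate}
Each step of kind (a) lowers $e$, so together they cost at most $nM^2$.

In a step of kind (b), the family over the normal space $Z^\nu$ is $\delta$-constant in a Milnor ball about $p$, near the general point of $Y'$. It therefore has a simultaneous normalisation there \cite{CL}. So the branches at $p$ deform as parametrised discs. To get multiplicity $M$ at $p$ it suffices that these discs pass through $p$ with multiplicities adding up to $M$, which is at most $2M$ conditions. Hence the step costs at most $2M$. By \eqref{gen2} there are at most $cn^2/M^2$ steps in all, so those of kind (b) cost at most $cn^2/M$.

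Now fix an integer $k$, and group the steps into rounds, each ending as soon as it contains $2k$ steps of kind (c). We stop after the first round in which at most $k$ of the corresponding $2k$ points end up on $\Theta$. In any other round the components added to $\Theta$ contain $k$ very general points, so by \eqref{gen1} the degree $e$ falls by at least $\sqrt k/c$. There are thus at most $1+cn/\sqrt k$ rounds, and the steps of kind (c) cost at most $2M^2(k+cn\sqrt k)$.

Choose first $M=O(1)$ large and then $k=n^2/O(1)$ small, so that the three bounds add up to less than $\eta n^2$. The process then runs until it stops. Let $z_0$ lie over a general point of the last stage. It has positive gain at $k$ very general points off $\Theta$. The $\delta$-invariants of $C_0$ add up to at most $cn^2$, so they are $O(1)$ at half of these points.
\end{proof}

\section{Obstructions at infinity}\label{obs}

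\subsection{Local coordinates}
Let $\xi\in U^\nu$ and $s_0\in H^0(L)$ be the images of $z_0$. At each $p\in J$ choose an algebraic trivialisation of $L$ and algebraic local coordinates $x,y$, with $\{x=0\}$ transverse to every branch of $C_0$. For $s$ near $s_0$ let $W_p(s)$ be the Weierstrass polynomial of $s$ in the variable $y$. Put $r=2\delta(C_0,p)+2$ and
$$
\tau_p(s)\ :=\ W_p(s)-W_p(s_0)\quad\text{mod }x^r.
$$
This is an algebraic map, holomorphic near $s_0$, with values in a vector space of dimension $O(1)$. It has two properties that we need.
\begin{itemize}
\item If $\tau_p(s)=0$ then $\{s=0\}$ has the same singularity at $p$ as $C_0$.
\item The value of the derivative $d\tau_p$ at $s$ on a section $\sigma$ depends only on $\sigma$ modulo $(s,x^r)$ near $p$.
\end{itemize}
Fix a Hermitian norm on $H^0(L)$. Call a nonempty subset $I\subset J$ \emph{obstructed} if there is a sequence of general points $s\to\xi$ of $U^\nu$, together with covectors $\mu_p$ depending on $s$, such that the functionals $\lambda_p=\mu_p\circ d\tau_p$ satisfy
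\begin{equation}\label{obstructed}
\Big\|\sum_{p\in I}\lambda_p\big|_{\TT_s}\Big\|\le1,\qquad
\big\|\lambda_p|_{T_sU}\big\|\to\infty\quad\text{for every }p\in I.
\end{equation}
Roughly, this says that in the limit the deformations $\TT_s$ do not move the singularities at $I$ independently.

For general $s$ near $\xi$, the connected components of the normalisation of $\{s=0\}$ in a Milnor ball about $p$ partition the branches of $C_0$ at $p$. We call the parts \emph{pieces}. They depend only on $\xi$, because $U^\nu$ is normal. A rational function on $\Cb_0$ which is finite over $p$ is \emph{continuous} at $p$ if it takes a single value on each piece, and \emph{discontinuous} otherwise.

\subsection{From obstructions to functions}

\begin{proposition}\label{local}
There is a number $D=O(1)$ with the following property. If $I$ is obstructed and $|I|\le n/D$, then there is a rational function on $\Cb_0$ of degree at most $Dn$ which is continuous at every point of $J\setminus I$, and discontinuous at no fewer than $|I|/D-D$ points of $I$.
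\end{proposition}

\begin{proof}
\emph{The model.}
By the curve selection lemma we may replace the sequence in \eqref{obstructed} by an arc. So $s$ is defined over $R=\C[[t]]$, and the $\lambda_p$ over $R[t^{-1}]$. The conditions \eqref{obstructed} now say the following. The functional $\sum\lambda_p$ takes values in $R$ on those sections in $\TT_s$ which are defined over $R$. Each $\lambda_p$ takes a value outside $R$ on some section which is defined over $R$ and lies in $\cc_s$ on the generic fibre.

Let $\mathcal X=\{s=0\}\subset S\times\operatorname{Spec}R$. After a base change, take a regular semistable model of the normalisation of its generic fibre, mapping to $\mathcal X$. Contract the components which map to points of $J$. This gives a normal surface $\CC\to\mathcal X$ with reduced central fibre $\CC_0$, which near $J$ is the normalisation of $\mathcal X$. One component $G$ of $\CC_0$ maps birationally to $C_0$, and the others avoid $J$. The points of $G$ over $p\in J$ correspond to the pieces. Write $\O_p$ for the completed semilocal ring of $\CC$ at these points, and $\A$ for the pullback of $A^a$ to $\CC$.
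\smallskip

\noindent\emph{An approximate section.}
By the trace map to $\omega_{\mathcal X/R}$, a section of $\omega_{\CC/R}\otimes\A^{-1}$ gives a section of $\O(K+L-aA)$ on $\mathcal X$. It lifts to $S\times\operatorname{Spec}R$, and so by \eqref{TT} gives a section in $\TT_s$ defined over $R$.

Near $p\in I$, where $uf$ is a unit, this identifies $\omega_{\CC/R}\otimes\A^{-1}$ with the conductor of $\mathcal X$. As $\mathcal X$ is smooth at the generic point of $C_0$, this conductor contains every section defined over $R$ which lies in the conductor of the generic fibre. So $\lambda_p$ is a functional on $\omega_{\CC/R}\otimes\A^{-1}$ modulo $x^r$, which does not take all its values in $R$. The ring $\O_p$ is finite and free over $R[[x]]$. By duality, $\lambda_p$ is the residue pairing with a polar part
$$
\theta_p\ \in\ x^{-r}\O_p[t^{-1}],
$$
defined modulo $\O_p[t^{-1}]$. Since $x^{-r}\O_p/\O_p$ is free over $R$, we can choose the representative so that
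\begin{equation}\label{theta}
\theta_p=t^{-k_p}\theta_p',\qquad k_p>0,\qquad\theta'_p\in x^{-r}\O_p,
\end{equation}
where the reduction $\bar\theta_p$ of $\theta'_p$ modulo $t$ does \emph{not} lie in $\O_p/t$.

Let $\Xi$ be a union of disjoint sections of $\CC$ through smooth points of $\CC_0$ away from $J$. Take enough of them on each component that $\omega_{\CC_0}\otimes\A^{-1}(-\Xi)$ has no sections. Then evaluation on $\Xi$ is a split injection on $H^0(\omega_{\CC/R}\otimes\A^{-1})$. So $\sum\lambda_p$ is a combination of these evaluations with coefficients in $R$. By Serre duality on the generic fibre, there is a meromorphic section $\phi$ of $\A$ with polar parts $\theta_p$ for $p\in I$, with simple poles along $\Xi$ having residues in $R$, and with no other poles on the generic fibre.
\smallskip

\noindent\emph{Removing $\Theta$.}
Fix an integer $j$. Consider the effective vertical divisors $\Delta$ not containing $G$ for which $\A^j(\Delta)$ has degree $\ge0$ on every component other than $G$. They include $0$, and by negative definiteness they are finite in number. Choose a maximal one.\footnote{The resulting multidegree is the $G$-reduced divisor of Baker and Norine \cite{BN}, and the argument that follows is Dhar's burning algorithm.} Then $\A^j(\Delta)$ has degree at most $jan$ on $G$.

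By maximality, any nonempty union of components other than $G$ contains a component on which the degree of $\A^j(\Delta)$ is less than the number of points where it meets the rest of $\CC_0$. Apply this to the components on which a given section is not identically zero. We find that
\begin{equation}\label{burn}
\parbox{0.8\textwidth}{for $0\le l\le j$, a section of $\A^{j-l}(\Delta)$ on $\CC_0$ which vanishes on $G$ is zero.}
\end{equation}
This remains true if we allow poles at the points over $I$.
\smallskip

\noindent\emph{An approximate equation.}
Consider the polynomials
$$
F(Y)=\sum_{l=0}^jf_lY^l,\qquad f_l\in H^0\big(S,A^{a(j-l)}\big)\otimes R[t^{-1}].
$$
They form a space of dimension at least $j^3/c$. Put $F_l=\frac1{l!}\partial^l_YF$, so that
\begin{equation}\label{taylor}
F_l(\phi-\theta)=\sum_{k\ge l}\binom kl(-\theta)^{k-l}F_k(\phi).
\end{equation}
Regard $F_l(\phi)$ as a meromorphic section of $\A^{j-l}(\Delta)$, and let $v_l$ be its least order of vanishing along a component of $\CC_0$. Call $F_l$ \emph{tame} if $v_l$ is finite and $v_l<v_k$ for all $k>l$. In this case let $\psi_l$ be the restriction of $t^{-v_l}F_l(\phi)$ to $\CC_0$.

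We claim that $\psi_l$ has no poles on $\Xi$. Let $\theta$ be the polar part of $\phi$ along one section of $\Xi$. Then $F_l(\phi-\theta)$ has no horizontal pole there. Since $\theta$ has residue in $R$, tameness and \eqref{taylor} show that $t^{-v_l}F_l(\phi-\theta)$ has no vertical pole either, and that it restricts to $\psi_l$. This proves the claim.

So $\psi_l$ is a section of $\A^{j-l}(\Delta)$ on $\CC_0$ with poles only over $I$, bounded there by $x^{-jr}$. These poles have total degree $j|I|\cdot O(1)\le jn$. By \eqref{burn} and Lemma \ref{cast}, the space of all such sections has dimension at most $O(1)\,j^2$.

Suppose that $F_0$ were tame for every $F\ne0$. Then the polynomials with $v_0\ge0$ would form an $R$-lattice of full rank, whose reduction modulo $t$ injects into this space. So for a suitable $j=O(1)$ there is a nonzero $F$ for which $F_0$ is \emph{not} tame. Fix it. Its leading coefficient has degree $O(1)$, so it does not vanish on the generic fibre of $\mathcal X$. Therefore
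\begin{equation}\label{nottame}
v_k\le v_0\quad\text{and}\quad v_k<\infty\qquad\text{for some }k\ge1.
\end{equation}

Divide by powers of a section of $\A$ which does not vanish on $J$. By \eqref{burn}, each tame $F_l$ then gives a nonzero rational function $\psi_l$ on $\Cb_0$ of degree $O(n)$. It is regular on $G$ over $J\setminus I$, so it is continuous there. Apply Lemma \ref{halphen} to each of these functions, and discard the points of $I$ on the resulting curves. By \eqref{gen1} we discard only $O(1)$ points.
\smallskip

\noindent\emph{The remaining points.}
Let $p\in I$ be a remaining point, and let $l$ be the largest index which minimises $v_l-lk_p$. By \eqref{theta} and \eqref{nottame} we have $l\ge1$. Since $k_p>0$, the polynomial $F_l$ is tame. Using \eqref{taylor} with $\theta=\theta_p$, we see that $t^{-v_l}F_l(\phi-\theta_p)$ lies in $\O_p$ and reduces to $\psi_l$. So $\psi_l$ lies in $\O_p/t$, and it is a unit by Lemma \ref{halphen}(i).

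Now use \eqref{taylor} for $F_{l-1}$. By the choice of $l$, the element
$$
t^{k_p-v_l}F_{l-1}(\phi-\theta_p)
$$
has no vertical pole, so it lies in $\O_p$. Modulo $t$ only the terms $k=l-1$ and $k=l$ survive. The second of these reduces to $-l\,\bar\theta_p\psi_l$, which is not in $\O_p/t$. So the first cannot reduce to an element of $\O_p/t$ either.

It follows that $v_{l-1}=v_l-k_p$. Thus $F_{l-1}$ is tame, and $\psi_{l-1}\notin\O_p/t$. By Lemma \ref{halphen}(ii), $\psi_{l-1}$ is discontinuous at $p$.

So each remaining point is a discontinuity of one of at most $j$ functions $\psi_l$. One of them serves for a proportion at least $1/j$ of the points.
\end{proof}

\begin{corollary}\label{unobs}
Some nonempty subset of $J$ is not obstructed.
\end{corollary}

\begin{proof}
Suppose not. Choose disjoint subsets $I_1,\ldots,I_T$ of $J$, each of size $N$, where $T$ and $N$ are $O(1)$ and will be fixed in this order. Let $\psi_1,\ldots,\psi_T$ be the functions given by Proposition \ref{local}, and put $j=TD$. For $f_i\in H^0(jA)$, the sums $\sum f_i\psi_i$ are sections of a line bundle on $\Cb_0$ of degree at most $2jn$. By Lemma \ref{cast} it has at most $O(1)\,j^2$ sections, with the constant independent of $T$. The tuples $(f_i)$ form a space of dimension at least $Tj^2/c$. So for a suitable $T$ there is a relation
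$$
f_1\psi_1+\ldots+f_T\psi_T=0
$$
with some $f_i\ne0$. At the points of $I_i$ all the functions other than $\psi_i$ are continuous. Therefore $f_i$ vanishes wherever $\psi_i$ is discontinuous, which is at no fewer than $N/D-D$ very general points. For a suitable $N$ this contradicts \eqref{gen1}.
\end{proof}

\section{Regeneration}\label{regen}

\subsection{Keeping a singularity}

\begin{proposition}\label{keep}
Every neighbourhood of $z_0$ in $Z^\nu$ contains a point at which $\beta\ne0$ and $\tau_p=0$ for some $p\in J$.
\end{proposition}

\begin{proof}
Suppose not, and let $I$ be as in Corollary \ref{unobs}. We work on the branch of the image of $Z$ in $H^0(L)$ determined by $z_0$.

By the \L ojasiewicz inequality on the smooth locus of this branch \cite{KP}, there is a $\rho<1$ such that the gradient of $\|\tau_p\|^2$ along the branch has norm at least $\|\tau_p\|^{2\rho}$ near $s_0$. Fix $\alpha$ with $0<\alpha<1-\rho$. Then, at general points $z$,
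\begin{equation}\label{loj}
\big\|\,\partial\big(\|\tau_p\|^{2\alpha}\big)\big|_{T_zZ}\big\|\ \to\ \infty\qquad\text{as }z\to z_0.
\end{equation}
Define
$$
\Phi(s)\ :=\ \|s-s_0\|^2+\sum_{p\in I}\|\tau_p(s)\|^{2\alpha}.
$$
Take points of the branch tending to $s_0$ at which $\beta$ has nonzero values $b_i$. Minimise $\Phi$ on the part of the level set $\{\beta=b_i\}$ in a small closed ball about $s_0$. The minimum values tend to zero, so the minimising points tend to $s_0$ and lie in the interior of the ball. By assumption no $\tau_p$ vanishes at them, so $\Phi$ is smooth there.

At a minimising point, $d\Phi\ge0$ on the tangent cone of the level set. This cone is complex, so $\partial\Phi$ vanishes on it. Applying \eqref{thom} to the deformation to the tangent cone shows that a general tangent space of the cone is a limit of tangent spaces of the level set. Hence there are general points $z\to z_0$ of $Z$ at which
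$$
\big\|\,\partial\Phi\big|_{T_zZ\cap\ker\beta}\big\|\ \to\ 0.
$$
The derivative of $\|s-s_0\|^2$ also tends to zero. So the functionals $\lambda_p=\partial\big(\|\tau_p\|^{2\alpha}\big)$, which have the form $\mu_p\circ d\tau_p$, have a sum tending to zero on $T_zZ\cap\ker\beta$. Each of them is unbounded on $T_zZ$ by \eqref{loj}.

Finally, use Proposition \ref{cone}(iv) to replace each $z$ by a nearby general point of $U^\nu$, keeping the same $\mu_p$. This gives \eqref{obstructed}, contradicting the choice of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z$ be a point given by Proposition \ref{keep}, close to $z_0$. Its curve $X_z$ lies in $\Vb$, and is integral by Proposition \ref{cone}(iii). It has the same singularity at $p$ as $C_0$. Since $z_0$ has positive gain at $p$, so does $z$. Therefore $X_z$ has genus less than $g$.
\end{proof}

\subsection{One node at a time}

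\begin{lemma}\label{versal}
Let $(S,L)$ be as in Theorem \ref{K3}, and let $C\in|L|$ be a large curve whose singular points other than nodes have total $\delta$-invariant $O(1)$. Then near $C$ the linear system $|L|$ is smooth over the product of the miniversal deformation spaces of the singularities of $C$.
\end{lemma}

\begin{proof}
The conductor of a node is its Tjurina ideal. So there is an ideal $\mathcal I\subset\O_S$ of finite colength, contained in the Tjurina ideal of $C$, with an exact sequence
$$
0\longrightarrow\O_S\longrightarrow L\otimes\mathcal I\longrightarrow\omega_{\Cb}\otimes K^{-1}(-D)\longrightarrow0,
$$
where $D$ is effective of degree $O(1)$ and the last term is pushed forward to $S$. It is enough to show that $H^1(L\otimes\mathcal I)=0$. As $H^1(\O_S)=0=H^2(L)$, this amounts to
$$
h^0\big(\Cb,K(D)\big)\ =\ h^2(\O_S).
$$
In the rational case $K(D)$ has negative degree and both sides are zero. In the K3 case we need $h^0(\O(D))=1$. Otherwise $\Cb$ has a nonconstant function of degree $O(1)$. Together with a general pencil in $|A|$ it maps $\Cb$ birationally into $\PP^1\times\PP^1$. The genus of $C$ is then $O(n)$, so $C$ is not large.
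\end{proof}

We use Shevchishin's local theorem \cite{Sh}. It says that in the miniversal deformation of a plane curve singularity with $\delta$-invariant $\delta_0$, every branch of the closure of the $k$-nodal locus contains curves with $\delta_0$ nodes. Near such a curve the branch is obtained by smoothing nodes, so for $k<\delta_0$ it contains curves with exactly $k+1$ nodes.

\begin{proof}[Proof of Theorem \ref{K3}]
By \eqref{lower} and Lemma \ref{almostnodal}, Lemma \ref{versal} applies to the general member of $V$. The general $\delta$-constant deformation of a plane curve singularity is nodal \cite{DH}, so this general member is nodal.

Let $X_z$ and $p$ be as in the proof of Theorem \ref{main}. Take a branch of $\Vb$ at $X_z$ containing the image of a neighbourhood of $z$. The general curves of both have genus $g$, so by semicontinuity they have the same total $\delta$-invariant near $p$. The $O(1)$ equations $\tau_p=0$ therefore cut out, in this branch, a family of integral curves of genus less than $g$. Let $W$ be the Zariski closure of one of its components, and $C$ a general member of $W$.

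By \eqref{lower} we have $\dim W\ge g-K.L-O(1)$. So $C$ is large by \eqref{upper}, and Lemmas \ref{almostnodal} and \ref{versal} apply to it. A branch of $\Vb$ at $C$ is thus the pullback of a product of branches of closures of nodal loci, one for each singular point of $C$. Since $C$ has genus less than $g$, at least one of these has fewer than the maximal number of nodes. By Shevchishin's theorem $\Vb$ contains integral curves with exactly $\delta+1$ nodes and no other singularities. By versality the nodes are independent, so these curves fill out an open subset of a component of $V_{g-1}(L)$.
\end{proof}

\end{document}
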